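\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Theorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\pr}{\operatorname{pr}}
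\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title{Smooth actions of lattices in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $C^\infty$ actions, on closed manifolds of any dimension, of cocompact lattices in a product of two trees. We prove that every such action preserves a smooth Riemannian metric, provided the lattice satisfies an expansion condition. No invariant measure is assumed, and these groups do not have property (T). This gives the conclusion of Zimmer's $p$-adic conjecture for irreducible lattices in products of rank one groups, such as $\PGL_2(\Q_p)\times\PGL_2(\Q_l)$. It also gives Burger--Mozes simple groups with no nontrivial smooth action on any closed manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper belongs to the part of the Zimmer program which deals with lattices in totally disconnected groups. Such a group has no interesting action on a manifold, and one expects that its higher rank lattices act only by isometries, whatever the dimension of the manifold.

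Zimmer conjectured this for volume preserving actions of lattices in simple $p$-adic groups of rank at least two. Lee and Miller \cite[Theorem 1.8]{LM} recently proved it for semisimple groups all of whose factors have rank at least two. For actions without an invariant measure, Gonen Cohen \cite{GC1,GC2} adapted the method of Brown, Fisher and Hurtado \cite{BFH}. His results need a simple factor of rank at least two and a bound on the dimension of the manifold. In \cite{GC1} he asks whether non-isometric $C^1$ actions exist in any dimension. He suspects that they do not, even when all factors have rank one, and describes this as currently out of reach.

Here we settle the case of rank one factors for $C^\infty$ actions. The algebraic structure of the lattice enters only through an expansion property, so we work with lattices in products of trees.

Let $T_1,T_2$ be locally finite biregular trees with all degrees at least three, and let $V_i$ be one of the two classes of vertices of $T_i$. We measure distance in \emph{steps}, a step being two edges. A \emph{segment} of length $N$ is a sequence $v_0,\dots,v_N$ in $V_i$, one step apart, lying in this order on a geodesic. A segment of positive length can be prolonged by one step in a fixed number $q_i\ge4$ of ways. Let $P_i$ be the operator which averages a function on $V_i$ over the vertices one step away.

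\begin{definition}
Let $\G<\operatorname{Aut}T_1\times\operatorname{Aut}T_2$ preserve $V=V_1\times V_2$ and act on it freely with finitely many orbits. We call $\G$ \emph{expanding} if the following two conditions hold, and also hold with the indices exchanged.
\begin{itemize}
\item[(E1)] $\G$ is transitive on the segments of $T_1$ of any given length.
\item[(E2)] There is $\lambda<1$ such that, for every segment $\sigma$ of $T_1$ with stabilizer $\G_\sigma$, the norm of $P_2$ on functions of mean zero on the finite set $\G_\sigma\backslash V_2$ is at most $\lambda$.
\end{itemize}
\end{definition}

Thus (E2) says that the graphs $\G_\sigma\backslash T_2$ are expanders. Our manifolds need not be connected, and smooth means $C^\infty$.

\begin{Theorem}
Every smooth action of an expanding lattice on a closed manifold preserves a smooth Riemannian metric.
\end{Theorem}

\begin{corollary}\label{arith}
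\leavevmode
\begin{enumerate}
\item Let $\G$ be an irreducible lattice in a finite product of noncompact almost simple algebraic groups over non-archimedean local fields of characteristic zero. Suppose that at least two factors have rank one. Then every smooth action of $\G$ on a closed manifold preserves a smooth Riemannian metric.
\item Let $\G$ be an irreducible cocompact lattice in $\PGL_2(k_1)\times\PGL_2(k_2)$, where $k_1,k_2$ are local fields of positive characteristic. Then every smooth action of $\G$ on a closed manifold has finite image.
\end{enumerate}
\end{corollary}

In (1) the image can be infinite. Lattices built from the Hamilton quaternions act on $S^2$ as dense groups of rotations.

\begin{corollary}\label{simple}
There is a finitely presented, torsion free, simple cocompact lattice in a product of two trees whose smooth actions on closed manifolds are all trivial.
\end{corollary}

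This group is one of those constructed by Burger and Mozes \cite{BM}. For comparison, the groups without volume preserving actions found by Fisher and Silberman \cite{FS} rely on torsion.

As in \cite{BFH}, we first prove that derivatives grow subexponentially and then obtain a metric by averaging. Neither step can be carried out in the usual way. For the second step strong property (T) is not available. We replace it by a trace estimate, related to the multiplicity argument of Sarnak and Xue \cite{SX}, which transfers the spectral gap in (E2) to the action on the manifold.

The first step is harder. It rests on Theorem \ref{tech}, a rigidity statement for invariant measures of an associated $\Z^2$ action. Since the dimension is arbitrary, we cannot exclude resonances between the exponents of the manifold and those of the trees, as is done in \cite{BRHW1,GC2}. Instead we show that certain conditional measures have many symmetries. Producing such symmetries from the dynamics along a Lyapunov hyperplane is an idea of Katok and Spatzier \cite{KSp}. It was carried to the nonuniform setting in \cite{KKRH}, where a measurable time change removes the distortion along a one-dimensional leaf. Our leaves have arbitrary dimension, and we show instead that the distortion carries little entropy. Finally, the symmetries act on the manifold through a Lie group and on the tree through a totally disconnected group. This forces many of them to move the tree alone.

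\section{Preliminaries}

From now on $\G$ is expanding, except in Section \ref{cors}. The letter $C$ denotes constants which may change from line to line.

\subsection{Mixing}
By (E1), for a segment $\sigma$ of length $N$ the set $\G_\sigma\backslash V_2$ is the set of $\G$-orbits of pairs $(\sigma',w)$, where $\sigma'$ has length $N$ and $w\in V_2$. Its cardinality is therefore comparable to $q_1^N$.

\begin{lemma}\label{mix}
There is an integer $C_0$ with the following property. Let $\sigma$ have length $N\ge1$, let $\varphi$ be a $\G_\sigma$-invariant function on $V_2$, and let $L\ge C_0N$. Then all values of $P_2^L\varphi$, and all averages of $\varphi$ over spheres of radius $L$, are within $q_1^{-N}\sup|\varphi|$ of the mean of $\varphi$.
\end{lemma}

\begin{proof}
On functions of mean zero, both operators have $\ell^2$ norm at most $C\lambda_1^L$ with $\lambda_1<1$ independent of $\sigma$. For $P_2^L$ this is (E2). The spherical average is a polynomial in $P_2$, whose values are those of the spherical functions of the tree. These decay exponentially in $L$, uniformly over the possible eigenvalues not exceeding $\lambda$. Passing from the $\ell^2$ norm to the supremum norm costs a factor $Cq_1^{N/2}$.
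\end{proof}

\subsection{The suspension}\label{susp}
Let $\G$ act smoothly on a closed manifold $X$. Fix a $\G$-equivariant family of Riemannian metrics $g_o$, $o\in V$, on $X$. Let $\Omega_i$ be the space of \emph{lines}, that is, of bi-infinite segments $\om_i:\Z\to V_i$. The space
$$Y=\G\backslash(\Omega_1\times\Omega_2\times X)$$
is compact. We write its points as $y=(\om_1,\om_2,x)$ and work with equivariant objects on the cover. An element $n=(n_1,n_2)\in\Z^2$ acts by
$$ny=(\om_1(\cdot+n_1),\,\om_2(\cdot+n_2),\,x).$$
It does not move $x$, but it replaces the metric $g_{o(0)}$ by $g_{o(n)}$, where $o(n)=(\om_1(n_1),\om_2(n_2))$. We put $a=(1,0)$ and $b=(0,1)$, and call these directions horizontal and vertical. Let
$$z(y)=(\om_1,\ \om_2|_{[0,\infty)},\ x)\mod\G.$$

A probability measure on $Y$ has \emph{uniform vertical past} if, conditionally on $z(y)$, the vertices $\om_2(-1),\om_2(-2),\dots$ are chosen successively and uniformly among the $q_2$ possibilities. For a $b$-invariant measure it is enough to ask this of $\om_2(-1)$. \emph{Uniform horizontal past} is defined by exchanging the indices.

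\subsection{Invariant manifolds and normal forms}
Let $\mu$ be an ergodic $\Z^2$-invariant probability measure on $Y$. We use the multiplicative ergodic theorem for $\Z^2$ \cite{Hu,BRHW2}. It splits a bounded linear cocycle into invariant measurable subbundles, on each of which $\log\|nv\|=\chi(n)+o(|n|)$ for a linear functional $\chi$.

Put $c=a+mb$, where $m$ is a large integer. Let $\chi_1,\dots,\chi_d$ be the functionals of $TX$ which are negative on $c$, counted with multiplicity. We call $-\chi_i(c)$ the \emph{weight} of the $i$-th coordinate of $\R^d$. For large $m$ the functionals can be ordered so that
$$\chi_i(b)=0,\ \ \chi_i(a)<0\quad(i\le d_0),\qquad\qquad \chi_i(b)<0\quad(i>d_0),$$
and so that the first $d_0$ weights are smaller than all the others. We call the first $d_0$ coordinates \emph{neutral}. The cases $d_0=0$ and $d=0$ are allowed.

Let $W(y)$ be the set of $x'\in X$ whose $g_{o(jc)}$-distance to $x$ tends to zero exponentially as $j\to+\infty$. For a.e.\ $y$ it is an immersed copy of $\R^d$. Let $\Xi_i(y)$ be the locally compact space of lines which agree with $\om_i$ from some time on. The stable set of $y$ under $c$ is the \emph{leaf}
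$$\cL(y)=\Xi_1(y)\times\Xi_2(y)\times W(y).$$
It injects into $Y$ because $\G$ acts freely on $V$.

Let $\cS$ be the Lie group of polynomial automorphisms of $\R^d$ which preserve the weighted degree of polynomials. It contains the translations. Let $\cR<\cS$ be the centralizer of all the matrices $e^{\chi(n)}=\operatorname{diag}(e^{\chi_i(n)})$. Elements of $\cS$ descend to the neutral coordinates. We write $\cS^0$, $\cR^0$ for the corresponding groups on $\R^{d_0}$, and $h^0$ for the image of $h$. Elements of $\cR$ fix the origin and preserve $\R^{d_0}\times\{0\}$. We denote by $\|h\|$ the maximum of $2$ and of the absolute values of the coefficients of $h^{\pm1}$.

\begin{proposition}\label{charts}
On a set of full measure there is a measurable family of diffeomorphisms $\theta_y:W(y)\to\R^d$, with $\theta_y(x)=0$, such that:
\begin{enumerate}
\item $\theta_{ny}\theta_y^{-1}=e^{\chi(n)}h(y,n)$ with $h(y,n)\in\cR$. For each $\e>0$ there are a set $\Lambda$ with $\mu(\Lambda)>1-\e$ and a constant $\ell$ such that $\|h(y,n)\|\le\ell e^{\e|n|}$ whenever $y,ny\in\Lambda$.
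\item If $y'\in\cL(y)$, then $\theta_{y'}\theta_y^{-1}\in\cS$.
\item The neutral part $\theta_y^0:W(y)\to\R^{d_0}$ depends only on $z(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply the normal form theorem of \cite{KaSa} to $c$ acting on the local stable manifolds. It gives measurable $C^\infty$ charts in which $c$ acts by elements of $\cS$ fixing $0$. The charts are unique up to such elements. For each $k$ they can be chosen with $C^k$ norms growing along orbits at an arbitrarily small exponential rate. They extend to $W(y)$ by contraction. Here and in the next subsection, if $c$ is not ergodic we work on its ergodic components, which all have the same exponents.

Let $\cV_t(y)$ be the space of functions on $W(y)$ which are polynomials of weighted degree at most $t$ in such a chart. Filtering by the order of vanishing at $x$ reduces the action of $c$ on this space to symmetric powers of $T_x^*W(y)$. Hence the weighted degree of a polynomial is the exponential growth rate of its jet at $x$ in the metrics $g_{o(jc)}$.

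We claim that a smooth function $p$ belongs to $\cV_t(y)$ if and only if all its jets, at all points of $W(y)$, have growth rate at most $t$. Necessity follows from the bounds on the charts. For sufficiency, note that the change from the chart at time $0$ to the chart at time $j$ is a polynomial of bounded degree $D$, with coefficients $O(e^{-\kappa j})$ for some $\kappa>0$. So the derivatives of order $k$ of $p$ in the chart at time $0$ are $O(e^{(t+1-\kappa k/D)j})$ as $j\to\infty$. They vanish when $k$ is large, so $p$ is a polynomial, and the claim follows. This description shows that $\cV_t(y)$ is unchanged when $y$ is replaced by $ny$ or by another typical point of $\cL(y)$.

For fixed $t$, the functions in $\cV_t(y)$ vanishing at $x$ form an invariant subquotient of a bundle of jets of functions on $X$. So the multiplicative ergodic theorem for $\Z^2$ applies to them. Choose measurably elements $p_1,\dots,p_d$ of the Lyapunov subspaces with functionals $-\chi_1,\dots,-\chi_d$, whose differentials at $x$ form a basis. Put $\theta_y=(p_1,\dots,p_d)$. Each $p_i$ has weighted degree $-\chi_i(c)$, so $\theta_y$ differs from the original chart by an element of $\cS$. This gives (2).

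The monomials in the $p_i$ form a basis of Lyapunov vectors. Expanding the coordinates of $\theta_{ny}$ in this basis gives (1). Here $\Lambda$ is a set on which the bases are uniformly nondegenerate and the error $o(|n|)$ is uniform.

Finally, let $t$ be the largest neutral weight. All functionals on $\cV_t(y)$ vanish on $b$, so its Lyapunov splitting is that of $a$ alone. This splitting is determined by $z(y)$, and we choose $p_1,\dots,p_{d_0}$ accordingly.
\end{proof}

\subsection{Partitions and entropy}\label{part}
Given a measurable partition $\zeta$, let $\mu_y^\zeta$ be its conditional measures. For $n\in\Z^2$ let $\zeta_n$ be the partition with $y'\in\zeta_n(y)$ if and only if $ny'\in\zeta(ny)$. Put $\zeta^k=\zeta_{-kc}$. We fix $\zeta$ such that, almost everywhere,
\begin{itemize}
\item $\zeta(y)$ is a relatively compact neighborhood of $y$ in $\cL(y)$;
\item the cells $\zeta^k(y)$ are nested, shrink to $y$ as $k\to+\infty$, and eventually contain any compact subset of $\cL(y)$ as $k\to-\infty$;
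\item $H(\zeta^1\mid\zeta)=h_\mu(c)<\infty$.
\end{itemize}
For $C^2$ diffeomorphisms of closed manifolds such partitions are provided by \cite[Lemma 3.1.1 and Corollary 5.3]{LY}. Our case reduces to that one. Indeed, $c$ is a locally constant skew product over a subshift of finite type. Embed the subshift in a horseshoe on $S^2$. Embed $X$ in a sphere $S^D$ so large that every diffeomorphism of $X$ extends to a diffeomorphism of $S^D$ isotopic to the identity. Then $c$ is the restriction of a diffeomorphism of $S^2\times S^D$ to a compact invariant set, and the stable manifolds meet this set in the leaves $\cL(y)$.

We need the following form of Pinsker's formula. For a finite partition $\cQ$ write $\cQ^I=\bigvee_{k\in I}\cQ^k$.

\begin{lemma}\label{pinsker}
If $\cT$ is a $c$-invariant $\sigma$-algebra and $\cB$ is a finite partition, then
$$H(\cB^{[1,N]}\mid\zeta\vee\cT)=H(\cB^{[1,N]}\mid\cT)+o(N).$$
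The same holds for every positive multiple of $c$.
\end{lemma}

\begin{proof}
For a finite $\cT$-measurable partition $\cQ$ and $r\ge0$, the chain rule gives
\begin{align*}
N\,H(\zeta^1\mid\zeta\vee\cQ^{[-r,r]})&\ge H(\zeta^N\mid\zeta\vee\cQ^{[-r,N+r]})\\
&\ge Nh_\mu(c)-H(\cQ^{[-r,N+r]}).
\end{align*}
Divide by $N$, let $N\to\infty$, and let $\cQ^{[-r,r]}$ increase to $\cT$. By the Abramov--Rokhlin formula, $H(\zeta^1\mid\zeta\vee\cT)\ge h_\mu(c\mid\cT)$.

Now choose a finite partition $\cQ$ refining $\cB$ with $H(\zeta^1\mid\zeta\vee\cQ^1)<\e$. Then
$$H(\cQ^{[1,N]}\mid\zeta\vee\cT)\ge N(h_\mu(c\mid\cT)-\e)\ge H(\cQ^{[1,N]}\mid\cT)-\e N-o(N).$$
So, given $\cT$, the mutual information of $\zeta$ and $\cQ^{[1,N]}$ is at most $\e N+o(N)$. It can only decrease when $\cQ$ is replaced by $\cB$.
\end{proof}

\section{Proof of Main Theorem}

Let $\alpha$ be a smooth action of $\G$ on a closed manifold $M$. We deduce the Main Theorem from Theorem \ref{tech}, which says that an ergodic invariant measure with uniform vertical past also has uniform horizontal past. We write $|\gamma|$ for the word length in $\G$.

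\subsection{Subexponential growth of derivatives}

\begin{proposition}\label{growth}
For all $k$ and $\e>0$ we have $\|\alpha(\gamma)\|_{C^k}\le C_{k,\e}\,e^{\e|\gamma|}$.
\end{proposition}

\begin{proof}
By the chain rule it suffices to treat $k=1$, see \cite[Lemma 6.4]{FM}. We must show that the metrics $g_o$ on $M$ change subexponentially with $o$. By symmetry we may suppose that $o$ moves horizontally.

Let $X$ be the bundle of tangent directions of $M$. For $y=(\om_1,\om_2,[v])$ put $\varphi(y)=\log(|v|_{o(a)}/|v|_{o(0)})$. If the growth is not subexponential, averaging along long orbit segments gives an $a$-invariant probability measure on $Y$ with $\int\varphi>0$.

Keep $z(y)$ and choose the past of $\om_2$ anew, uniformly. This operation commutes with $a$ and does not change $\int\varphi$. Push the new measure by $-jb$ for $j\ge0$, and take a limit of Ces\`aro averages. Having uniform vertical past is a closed convex condition preserved by $-b$. The integral is preserved too, since $\varphi\circ b-\varphi$ is a coboundary for $a$. We obtain a $\Z^2$-invariant measure with uniform vertical past and $\int\varphi>0$.

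The $\sigma$-algebras generated by $z((-jb)y)$ increase to the full $\sigma$-algebra. So every $b$-invariant function is measurable with respect to $z$, and almost all ergodic components have uniform vertical past. Let $\mu$ be such a component with $\int\varphi\,d\mu>0$.

Apply Theorem \ref{tech} to $\mu$, and also to its image under reversal of $\om_1$. Condition on $(\om_1(0),\om_2,x)$. Each of $\om_1(1)$ and $\om_1(-1)$ is then uniformly distributed given the other. Since the degree of $\om_1(0)$ is at least three, both are uniform on the sphere of radius one. Hence $\int\varphi\,d\mu=-\int\varphi((-a)y)\,d\mu=-\int\varphi\,d\mu$, a contradiction.
\end{proof}

\subsection{A spectral gap}
Let $\mathcal H$ be the real Hilbert space of square integrable half-densities on $M\times M$. Let $\pi$ be the orthogonal representation given by the diagonal action. By Proposition \ref{growth}, for smooth $\xi\in\mathcal H$ every Sobolev norm of $\pi(\gamma)\xi$ grows subexponentially in $|\gamma|$.

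Let $\mathcal E$ be the Hilbert space of equivariant maps $F:V\to\mathcal H$, with the scalar product averaged over $\G\backslash V$. The operators $P_1,P_2$ act on $\mathcal E$ as self-adjoint contractions.

\begin{proposition}\label{gap}
There is $\rho<1$ such that $\|P_2\|\le\rho$ on the orthogonal complement of the constant maps in $\mathcal E$.
\end{proposition}

\begin{proof}
For $F\in\mathcal E$, a segment $(v_0,v_1,v_2)$ of $T_1$ and $w\in V_2$, put
$$f(v_0,v_1,v_2;w)=F(v_2,w)-\frac1{q_1}\sum_{v_2'}F(v_2',w),$$
where $v_2'$ runs over the prolongations of $(v_0,v_1)$. The map $F\mapsto f$ is a bounded operator into the analogous space of equivariant maps, and it commutes with $P_2$. We estimate the spectral measure of $f$ when $F$ has smooth values.

Let $R$ be large and $L=2C_0R$. Choose $(v,w)$ uniformly in a fixed set of representatives of $\G\backslash V$. Choose $u$ uniformly on the sphere of radius $R$ about $v$. Independently, let $w'$ be the result of $L$ steps of the walk $P_2$ from $w$. Write $f_u(\cdot)$ for $f$ evaluated on the last two steps of $[v,u]$. These two steps, together with $w$, are uniformly distributed modulo $\G$. Therefore
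$$\langle P_2^Lf,f\rangle=\E\,\langle f_u(w'),f_u(w)\rangle .$$

Let $\Pi$ be the spectral projection of a Laplacian on $M\times M$ to the eigenvalues at most $e^{\e R}$. Its rank is at most $Ce^{\e R\dim M}$. All Sobolev norms of $f_u(w)$ are subexponential in $R$, so $\|(1-\Pi)f_u(w)\|\le q_1^{-R}$ for large $R$. For fixed $v,w,w'$ put $A=\E_u\,f_u(w')\otimes f_u(w)$. The Cauchy--Schwarz inequality for Hilbert--Schmidt operators gives
\begin{equation}\label{trace}
\big|\E_u\langle f_u(w'),f_u(w)\rangle\big|\le(\operatorname{rank}\Pi)^{1/2}\|A\|_{HS}+Cq_1^{-R}.
\end{equation}
If $u'$ is an independent copy of $u$, then
$$\|A\|_{HS}^2=\E_{u,u'}\,\varphi_{uu'}(w)\varphi_{uu'}(w'),\qquad\varphi_{uu'}(\cdot)=\langle f_u(\cdot),f_{u'}(\cdot)\rangle .$$

The functions $\varphi_{uu'}$ are uniformly bounded. Outside an event of probability $Cq_1^{-R/2}$, the segment $\sigma=[u,u']$ has length between $R$ and $2R$ and contains the last two steps of both $[v,u]$ and $[v,u']$. In that case $\varphi_{uu'}(w)$ is given by a $\G$-invariant function of the pair $(\sigma,w)$. By the definition of $f$, the average of this function over the last vertex of $\sigma$ is zero. By (E1), $\varphi_{uu'}$ has mean zero on $\G_\sigma\backslash V_2$. Lemma \ref{mix} now gives $|\E_{w'}\varphi_{uu'}(w')|\le Cq_1^{-R}$.

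Thus $\E\|A\|_{HS}^2\le Cq_1^{-R/2}$. For small $\e$, \eqref{trace} yields $\langle P_2^Lf,f\rangle\le Cq_1^{-R/8}$. Since $L$ is even, the spectral measure of $f$ is carried by $[-\rho,\rho]$ with $\rho=q_1^{-1/(16C_0)}$. This number does not depend on $F$, so by density the conclusion holds for all $F\in\mathcal E$.

Suppose now that $F$ lies in the spectral subspace of $P_2$ for the complement of $[-\rho,\rho]$. Then $f=0$. As all degrees are at least three, $F(\cdot,w)$ is constant on every sphere of radius one, and hence on $V_1$. In particular $P_1F=F$. The same argument with the indices exchanged shows that $F$ does not depend on $w$ either.
\end{proof}

\subsection{The invariant metric}
Given a smooth $\xi\in\mathcal H$, let $F\in\mathcal E$ be equal to $\xi$ on the chosen representatives, and let $o$ be one of them. Then
$$A_n\xi:=(P_2^nF)(o)=\sum_\gamma p_n(\gamma)\pi(\gamma)\xi,$$
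where $p_n$ is a probability measure carried by $\{|\gamma|\le Cn\}$. By Proposition \ref{gap}, $A_n\xi$ converges exponentially fast in $L^2$ to a $\G$-invariant vector $\bar\xi$. The Sobolev norms of $A_n\xi$ grow subexponentially. As in \cite{FM}, interpolation applied to $A_{n+1}\xi-A_n\xi$ shows that the convergence is exponentially fast in every $C^k$.

Let $\xi_0$ be everywhere positive. Let $\xi_1\ge0$ vanish on the diagonal, with positive definite Hessian in the second variable there. By Proposition \ref{growth}, $A_n\xi_0$ and the corresponding Hessian of $A_n\xi_1$ are bounded below by $e^{-o(n)}$. The convergence is exponentially fast, so $\bar\xi_0$ is positive and the Hessian of $\bar\xi_1$ is positive definite.

The smooth invariant function $\bar\xi_1/\bar\xi_0$ vanishes on the diagonal together with its differential. Its Hessian in the second variable is an invariant Riemannian metric on $M$. This proves the Main Theorem. \qed

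\subsection{Proofs of the corollaries}\label{cors}
The conclusion of the Main Theorem passes to subgroups of finite index, by inducing the action to a finite union of copies of $M$. It passes to overgroups of finite index by averaging the metric. We also use the following observation.

\begin{lemma}\label{comm}
Let $\G$ be an irreducible arithmetic lattice of higher rank with a smooth action $\alpha$. Let $\Delta<\G$ be an infinite commensurated subgroup which preserves a Riemannian metric. Let $L$ be the identity component of the closure of $\alpha(\Delta)$. Then $\alpha^{-1}(L)$ has finite index in $\G$.
\end{lemma}

\begin{proof}
The compact Lie group $L$ does not change when $\Delta$ is replaced by a subgroup of finite index. So $\alpha(\G)$ normalizes $L$, and $\alpha^{-1}(L)$ is an infinite normal subgroup. The normal subgroup theorem \cite{Ma} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{arith}]
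By arithmeticity \cite{Ma,Ve} we may assume that $\G$ is a torsion free congruence $S$-arithmetic subgroup of a simply connected, absolutely almost simple group over a global field. This group is anisotropic at the archimedean places.

Suppose first that there are two factors. Strong approximation gives (E1) for the two Bruhat--Tits trees. The groups $\G_\sigma$ are congruence lattices in a single factor. So (E2) holds as soon as the trivial representation of that factor is isolated in the automorphic spectrum. This is Clozel's theorem \cite{Cl} in case (1). In case (2) it follows from Drinfeld's theorem \cite{Dr} and the Jacquet--Langlands correspondence. Hence the Main Theorem applies. In case (2) the image lies in a compact Lie group, and it is finite because all linear representations of $\G$ in characteristic zero have finite image \cite{Ma,Ve}.

If there are more factors, choose two of rank one. Let $\Delta$ consist of the elements of $\G$ lying in fixed compact open subgroups of all the others. Then $\Delta$ preserves a metric by the case just treated, and Lemma \ref{comm} finishes the proof.
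\end{proof}

\begin{proof}[Proof of Corollary \ref{simple}]
Let $\G_0<\PGL_2(\Q_p)\times\PGL_2(\Q_l)$ be one of the quaternionic lattices described in \cite{BM}. It is the fundamental group of a one-vertex square complex covered by a product of trees. The vertical generators generate the stabilizer $\Delta$ of a vertex of the first tree. This subgroup is commensurated and has infinite index.

We use a variant of a construction of Wise \cite{Wi}. Add a horizontal generator $t$ commuting with all vertical generators. This gives another such complex, with fundamental group
$$\G_1=\langle\G_0,t\mid[t,\Delta]=1\rangle .$$
By \cite[Theorem 6.5]{BM}, the group of any such complex embeds in a virtually simple, torsion free cocompact lattice in a product of two trees. Let $\G$ be the simple subgroup of finite index of a lattice obtained in this way from $\G_1$.

A nontrivial smooth action $\alpha$ of $\G$ is faithful. By Corollary \ref{arith}, $\G\cap\G_0$ preserves a metric. Choose $k\ge1$ with $t^k\in\G$. Then $\alpha(t^k)$ commutes with the closure of $\alpha(\G\cap\Delta)$. By Lemma \ref{comm} and faithfulness, $t^k$ commutes with a subgroup of finite index of $\G_0$. But by Britton's lemma its centralizer in $\G_0$ is $\Delta$, a contradiction.
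\end{proof}

\section{The technical Theorem}

\begin{theorem}\label{tech}
Let an expanding lattice act smoothly on a closed manifold $X$. Let $\mu$ be an ergodic $\Z^2$-invariant probability measure on the suspension $Y$. If $\mu$ has uniform vertical past, then it has uniform horizontal past.
\end{theorem}

No assumption is made on the Lyapunov exponents. They may vanish, be multiple, or be proportional to one another.

\subsection{Outline of the proof of Theorem \ref{tech}}
The element $b$ is neutral along $\Xi_1(y)$ and along the first $d_0$ coordinates of $W(y)$. It contracts the remaining directions of the leaf. In Section \ref{cond} we take conditional measures along the neutral directions. We show that they all project to one measure $\nu$ on the quotient of the leaf by the contracted directions.

The \emph{shape} of $\nu$ seen from $y$ is therefore independent of the past of $\om_2$. Moving along this random past changes the shape only by a subexponential distortion. By Lemma \ref{mix}, the same motion randomizes the horizontal line modulo $\G$. In Section \ref{shape} we conclude that the shape carries almost no information about the two lines.

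So there are many points of a leaf, with different horizontal pasts, from which $\nu$ has the same shape. In Section \ref{concl} we turn them into symmetries of $\nu$ and show that enough of these act trivially on the manifold.

\section{Conditional measures in the neutral direction}\label{cond}

Let $W^0(y)$ be the quotient of $W(y)$ by the fibers of $\theta^0_y$. By Proposition \ref{charts}(2), the space and the projection
$$\bar\cL(y)=\Xi_1(y)\times W^0(y),\qquad\pr:\cL(y)\to\bar\cL(y)$$
depend only on the leaf. The \emph{slice}
$$\Sigma(y)=\Xi_1(y)\times\{\om_2\}\times\theta_y^{-1}(\R^{d_0}\times\{0\})$$
contains $y$, and $\pr$ maps it homeomorphically onto $\bar\cL(y)$. By Proposition \ref{charts}(1) we have $\Sigma(ny)=n\Sigma(y)$.

Choose measurably a typical point in each cell of $\zeta$, and use its chart as the \emph{reference chart} of the cell. In this chart $\Sigma(y)$ is described by a parameter $s(y)$. It consists of $\om_2$ and of a polynomial map $\R^{d_0}\to\R^{d-d_0}$ of bounded degree. Let $\eta$ be the refinement of $\zeta$ by the values of $s$, and put
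$$h_0=H(\zeta^1\mid\eta)<\infty .$$
The conditional measures $\mu_y^{\eta^{-k}}$, $k\ge0$, are the normalized restrictions to $\zeta^{-k}(y)$ of one Radon measure on $\Sigma(y)$. Let $\nu_y$ be its image on $\bar\cL(y)$. It is defined up to a scalar and is $\Z^2$-equivariant.

\begin{proposition}\label{hol}
There is a set of full measure such that $\nu_y$ and $\nu_{y'}$ are proportional whenever $y,y'$ belong to this set and to the same leaf.
\end{proposition}

This is a nonuniform version of the product lemma of Einsiedler and Katok \cite{EK}. For smooth actions on manifolds, the corresponding additivity of entropy is proved in \cite{BRHW2}.

\begin{proof}
Estimates $o(N)$ for random quantities are meant in probability. By Proposition \ref{charts}(1), $\log\|h(y,n)\|=o(N)$ uniformly for $|n|\le CN$. Fix an integer $J>m$ so large that
\begin{equation}\label{J}
\chi_i(kc-JNb)\ge N\qquad\text{for } i>d_0,\ \ 0\le k\le N,
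\end{equation}
and put $\tau=\zeta_{-JNb}$. The cells of $\tau$ are thin tubes around slices.

\smallskip
\emph{Step 1. We show that $H(\zeta^N\mid\zeta\vee\tau)\le Nh_0+o(N)$.}
By the chain rule and invariance, the left side is the sum over $0\le k<N$ of $H(\zeta^1\mid\zeta\vee\zeta_n)$, where $n=kc-JNb$. Choose $y,y'$ with law $\mu$, independently in the same cell of $\zeta\vee\zeta_n$.

In the chart $\theta_{ny}$, the slice of $y'$ is the graph of a polynomial whose coefficients are bounded in probability. We have $\theta_y=h(y,n)^{-1}e^{-\chi(n)}\theta_{ny}$. The map $e^{-\chi(n)}$ does not contract the neutral coordinates, and by \eqref{J} it contracts the others by at least $e^{-N}$. The map $h(y,n)^{-1}$ preserves $\R^{d_0}\times\{0\}$. So in the chart $\theta_y$ the coefficients are at most $e^{-N+o(N)}$. Moreover, $\om_2$ and $\om_2'$ agree on $[-N/2,\infty)$ with probability tending to one.

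Thus the distance between $s(y)$ and $s(y')$ tends to zero in probability, uniformly in $k$. Let $\cQ$ be a finite partition according to the value of $s$, with boundaries of measure zero. Then $\cQ(y)=\cQ(y')$ with probability tending to one, so $H(\cQ\mid\zeta\vee\zeta_n)\to0$. Hence
$$H(\zeta^1\mid\zeta\vee\zeta_n)\le H(\zeta^1\mid\zeta\vee\cQ)+o(1).$$
The first term on the right decreases to $h_0$ as $\cQ$ is refined.

\smallskip
\emph{Step 2. We show that $-\log\mu_y^\tau(\zeta(y))=o(N)$.}
Let $n=-JNb$ and $0<\e<1/2$. There is $\ell$ such that, for large $N$, the following hold on a set of measure greater than $1-\e$:
\begin{itemize}
\item $\|h(y,n)\|\le e^{\e N}$;
\item $\zeta(y)$ contains every point of $\cL(y)$ with $|\theta_y|<1/\ell$ whose lines agree with those of $y$ on $[-\ell,\infty)$;
\item on $\zeta(ny)$ the lines are constant on $[\ell,\infty)$ and $|\theta_{ny}|\le\ell$, and $\theta_{ny}$ differs from the reference chart by an element of norm at most $\ell$.
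\end{itemize}
Take two points of this set in one cell of $\tau$. Suppose that their horizontal lines agree on $[-\ell,\infty)$, and that their neutral coordinates in the reference chart of $\zeta(ny)$ differ by less than $e^{-2\e N}$. By \eqref{J} and the formula for $\theta_y$ used in Step 1, they lie in one cell of $\zeta$.

So within each cell of $\tau$ this set meets at most $C_\ell e^{2d_0\e N}$ cells of $\zeta$. Its points with $\mu_y^\tau(\zeta(y))<e^{-(2d_0+1)\e N}$ therefore have total measure tending to zero.

\smallskip
\emph{Step 3. A lower bound for projected measures.}
Let $B_y(t)$ be the set of points of $\cL(y)$ whose horizontal line agrees with $\om_1$ on $[-t,\infty)$ and whose $i$-th coordinate in $\theta_y$ has absolute value at most $e^{t\chi_i(a)}$ for each $i\le d_0$. It is a union of fibers of $\pr$.

Fix $\e>0$. The element $n=-JNb$ maps $\tau(y)$ onto $\zeta(ny)$. With probability tending to one it maps $\zeta^N(y)$ into $B_{ny}((1-\e)N)$, because $\chi_i(n)=0$ for $i\le d_0$. Steps 1 and 2 and the invariance of $\mu$ now give
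\begin{equation}\label{box}
-\log\mu_y^\zeta\big(B_y((1-\e)N)\big)\le I_N(y)+o(N),
\end{equation}
where $I_N\ge0$ and $\E I_N\le Nh_0+o(N)$. Here $I_N$ is the information function of $\zeta^N$ given $\zeta\vee\tau$, evaluated at $(JNb)y$.

\smallskip
\emph{Step 4. Comparison of two measures on a slice.}
Let $\kappa_y$ be the probability measure on $\Sigma(y)$ with the same projection as $\mu_y^\zeta$. It is constant on cells of $\eta$. For $k\ge0$ put
$$p_k=\mu^\eta_y(\zeta^k(y)),\qquad p_k'=\kappa_y(\zeta^k(y)),\qquad
\rho_k=\sum_A\Big(\frac{\mu_y^\eta(A)\,\kappa_y(A)}{p_k\,p'_k}\Big)^{1/2},$$
where $A$ runs over the cells of $\zeta^{k+1}$ in $\zeta^k(y)$. These numbers are positive almost everywhere, and $\rho_k\le1$. On each cell of $\eta$, the sequence $(p_k'/p_k)^{1/2}/(\rho_0\cdots\rho_{k-1})$ is a martingale of mean at most one. So it is bounded in probability.

Let $K=\lfloor(1-2\e)N\rfloor$. By Proposition \ref{charts}(1), with probability tending to one $\Sigma(y)\cap B_y((1-\e)N)\subset\zeta^K(y)$. Using \eqref{box} we get
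$$2\sum_{k<K}(1-\rho_k)\le\log\frac{p_K}{p'_K}+o(N)\le I_N+\log p_K+o(N).$$
The left side is at most $2N$. The function $-\log p_K$ is a Birkhoff sum of an integrable function of mean $h_0$, so $-K^{-1}\log p_K$ is uniformly integrable. Integrating over the event where the error is at most $\e N$ gives $\sum_{k<K}\E(1-\rho_k)\le C\e N+o(N)$. As $\e$ is arbitrary, $\E(1-\rho_k)$ tends to zero in the Ces\`aro sense.

Choose $k_j\to\infty$ such that $\E(1-\rho_{k_j+i})\to0$ for every $i\in\Z$. Fix $r$. The measures $\mu_y^\eta$ and $\kappa_y$, conditioned on $\zeta^{k_j-r}(y)$, give two distributions on the cells of $\zeta^{k_j+r}$. The total variation distance between them tends to zero in probability.

Now translate by $-k_jc$, and put $\lambda_y^j=\pr_*\mu_y^{\zeta^{-k_j}}$. After passing to a subsequence, the following holds for a.e.\ $y$ and all $r$. The lifts of $\lambda_y^j$ and $\nu_y$ to $\Sigma(y)$, conditioned on $\zeta^{-r}(y)$, have asymptotically the same distribution on the cells of $\zeta^r$. These cells shrink to points, while the sets $\zeta^{-r}(y)$ exhaust the leaf. Hence suitable multiples of $\lambda_y^j$ converge vaguely to $\nu_y$. If $y'\in\cL(y)$, then $\lambda^j_{y'}=\lambda^j_y$ for large $j$. The proposition follows.
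\end{proof}

\section{Shapes and their entropy}\label{shape}

\subsection{The space of shapes}
Fix a model line $\om$ in $T_1$, and let $\Xi$ be the space of lines which eventually agree with it. Let $\cM$ be the set of Radon measures on $\Xi\times\R^{d_0}$ with $(\om,0)$ in their support. We take them modulo scalars and modulo the compact group of automorphisms of $T_1$ fixing $\om$. Then $\cM$ is a standard Borel space with a Borel action of $\cR^0$.

An automorphism carrying $\om_1$ to $\om$, together with $\theta_y^0$, carries $\nu_y$ to a point $\Phi(y)\in\cM$. This is the shape at $y$. Propositions \ref{hol} and \ref{charts}(3) show that
\begin{equation}\label{state}
\Phi(y)\text{ is almost everywhere a function of }z(y).
\end{equation}
By equivariance,
\begin{equation}\label{equiv}
\Phi(ny)=D^{n_1}h^0(y,n)\,\Phi(y).
\end{equation}
Here $D$ is induced by a translation along $\om$ and by $e^{\chi(a)}$, and it commutes with $\cR^0$.

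We now discretize the orbits of $\cR^0$. By a theorem of Kechris \cite{Ke}, there are a Borel set $\cC\subset\cM$ meeting every orbit and a neighborhood $U$ of the identity such that $U\phi\cap\cC=\{\phi\}$ for all $\phi\in\cC$. Take a neighborhood $U_1$ with $U_1U_1^{-1}\subset U$. The set $\{\|h\|\le r\}$ is covered by at most $r^C$ right translates of $U_1$. Each of them sends a given shape to at most one point of $\cC$. So for every $\phi\in\cM$ and $r\ge2$,
\begin{equation}\label{count}
\#\big(\{h\phi:\|h\|\le r\}\cap\cC\big)\le r^C.
\end{equation}
Choose measurably $u(\phi)\in\cR^0$ with $u(\phi)\phi\in\cC$.

Fix $\e>0$. Take $\Lambda$ and $\ell$ as in Proposition \ref{charts}(1), arranging also that $\|u(\Phi(y))\|\le\ell$ on $\Lambda$. Put
$$\Psi(y)=u(\Phi(y))\,\Phi(y)\quad\text{for }y\in\Lambda,\qquad\Psi(y)=*\quad\text{for }y\notin\Lambda .$$
Suppose that $y,ny\in\Lambda$. By \eqref{equiv} and \eqref{count}, $\Psi(ny)$ then lies in a set determined by $n$ and $\Psi(y)$, of cardinality at most
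\begin{equation}\label{choices}
(\ell e^{\e|n|})^C.
\end{equation}
Here and below $C$ does not depend on $\e$. Choose an integer $T\ge\e^{-1}\log(2\ell)$. Let $\cT$ be the $\sigma$-algebra generated by the functions $\Psi((kTc)y)$, $k\in\Z$.

\subsection{Near independence of shapes and lines}
Let $\cB_N$ be the finite partition according to the $\G$-orbit of $(\om_1|_{[-N,0]},\om_2|_{[-mN,0]})$. It has at most $Ce^{Nh_*}$ elements, where $h_*=\log q_1+m\log q_2$. From now on $N$ is a multiple of $T$. Since $\G$ acts freely on $V$, the partition $\cB_N$ is the join of $N/T$ consecutive translates of $\cB_T$ under $Tc$.

\begin{proposition}\label{indep}
$\displaystyle\lim_{N\to\infty}\frac1NH(\cB_N\mid\zeta\vee\cT)\ge h_*-C\e$.
\end{proposition}

\begin{proof}
Let $L=C_0N$, $y^*=(Lb)y$ and $z^*=z(y^*)$. Conditionally on $z^*$, the part of $\om_2$ before time $L$ is uniformly random. In particular, $\om_2(0)$ is uniform on a subset containing at least half of the sphere of radius $L$ about $\om_2(L)$. By Lemma \ref{mix}, each $\G$-orbit of $(\om_1|_{[-N,0]},\om_2(0))$ has conditional probability at most $Cq_1^{-N}$. The $q_2^{mN}$ further prolongations of $\om_2$ are equally likely, and they give distinct cells of $\cB_N$. Hence
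$$H(\cB_N\mid z^*)\ge Nh_*-C .$$

Let $\Psi_N$ be the sequence of values $\Psi((-kTc)y)$, $0\le k\le N/T$. We count its possible values when $z^*$ is given and $y^*\in\Lambda$. By \eqref{state}, $\Psi(y^*)$ is known. There are $2^{N/T+1}$ choices for the positions of the symbol $*$. Apply \eqref{choices} from $y^*$ to the first remaining position, and then from each remaining position to the next. The total length of these jumps is at most $CN$. So the logarithm of the number of possibilities is at most
$$C\e N+C(N/T+1)\log(2\ell)\le C\e N+O(1).$$
The event $y^*\notin\Lambda$ has probability at most $\e$. Discarding it costs at most $\e Nh_*+O(1)$ in entropy. Therefore
\begin{equation}\label{lower}
H(\cB_N\mid\Psi_N)\ge H(\cB_N\mid\Psi_N,z^*)\ge N(h_*-C\e)-O(1).
\end{equation}

The same bound holds if $\Psi$ is replaced by a finite partition $\cQ$ measurable with respect to it. By Pinsker's formula, the entropy of $\cB_T$ under $Tc$ relative to the factor generated by $\cQ$ is at least $T(h_*-C\e)$. Letting these factors increase to $\cT$, we obtain $\lim N^{-1}H(\cB_N\mid\cT)\ge h_*-C\e$. It remains to apply Lemma \ref{pinsker} to $Tc$.
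\end{proof}

\section{Conclusion of the proof of Theorem \ref{tech}}\label{concl}

Let $\mathcal A(y)$ be the group of automorphisms of $T_1$ which fix $\om_1|_{[t,\infty)}$ for some $t$. It is locally compact and totally disconnected, and it acts on $\Xi_1(y)$. The Lie group $\cS^0$ acts on $W^0(y)$ through $\theta^0_y$. Let
$$\cG(y)<\mathcal A(y)\times\cS^0$$
be the closed subgroup which preserves $\nu_y$ up to a scalar. Put $\cG_0(y)=\cG(y)\cap\mathcal A(y)$. As a group of automorphisms of $T_1$, $\cG_0(y)$ does not change along the orbit of $a$.

\begin{lemma}\label{lie}
$\cG_0(y)$ has at most countable index in the projection of $\cG(y)$ to $\mathcal A(y)$.
\end{lemma}

\begin{proof}
The locally compact group $\cG/\cG_0$ maps continuously and injectively into $\cS^0$, so it is a Lie group. The image of the identity component $\cG^\circ$ is dense in the identity component of $\cG/\cG_0$. Since $\mathcal A$ is totally disconnected, $\cG^\circ\subset\cS^0$. So $\cG_0\cG^\circ=\cG_0\times\cG^\circ$ is closed, and it is the full preimage of that component. It is thus open in $\cG$ and has at most countable index. Its projection to $\mathcal A$ is $\cG_0$.
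\end{proof}

Let $r(y)\le q_1$ be the cardinality of the orbit of $\om_1(-1)$ under the stabilizer of $\om_1(0)$ in $\cG_0(y)$. This function does not depend on the choices made in Section \ref{shape}.

\begin{lemma}\label{full}
$r(y)=q_1$ almost everywhere.
\end{lemma}

\begin{proof}
Take a typical $y\in\Lambda$ and a typical point $y'$ of its cell of $\zeta\vee\cT$. Then $\Psi(y')=\Psi(y)$, so $\Phi(y')\in\cR^0\Phi(y)$. By Proposition \ref{hol}, $\nu_{y'}$ is proportional to $\nu_y$. Together with Proposition \ref{charts}(2), this gives an element of $\cG(y)$ carrying $\om_1$ to $\om'_1$. By Lemma \ref{lie},
$$\om_1'\in\bigcup_i g_i\,\cG_0(y)\,\om_1$$
for countably many $g_i\in\mathcal A(y)$ which do not depend on $y'$.

Fix $i$. Choose $t$ such that $g_i$ fixes $\om_1|_{[t,\infty)}$ and all horizontal lines in $\zeta(y)$ agree on $[t,\infty)$. The orbit of $\om_1(-N)$ under the stabilizer of $\om_1(t)$ in $\cG_0(y)$ has $\prod_{j=-t}^{N-1}r((-ja)y)$ points. The vertical lines in $\zeta(y)$ also agree from some time on. So the points $y'\in\zeta(y)$ with $\om_1'\in g_i\cG_0(y)\om_1$ meet at most
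$$C(y,i)\,q_2^{mN}\prod_{j=0}^{N-1}r((-ja)y)$$
cells of $\cB_N$.

Finitely many indices $i$ carry all but an arbitrarily small part of $\mu_y^{\zeta\vee\cT}$. Hence the entropy of $\cB_N$ for this measure is at most
$$mN\log q_2+\sum_{j=0}^{N-1}\log r((-ja)y)+o(N).$$
Divide by $N$ and integrate, using the trivial bound outside $\Lambda$. Comparison with Proposition \ref{indep} gives $\int\log r\,d\mu\ge\log q_1-C\e$. Since $\e$ is arbitrary, the lemma follows.
\end{proof}

The stabilizer of $\om_1(0)$ in $\cG_0(y)$ is compact, so it preserves $\nu_y$ exactly. It acts trivially on $W^0(y)$. By Lemma \ref{full} it permutes the $q_1$ possible values of $\om_1(-1)$ transitively. Thus, under $\nu_y$, the vertex $\om_1(-1)$ is uniformly distributed given $\om_1|_{[0,\infty)}$ and the point of $W^0(y)$.

Let $\xi$ be the partition of $Y$ according to $(\om_1|_{[0,\infty)},\om_2,x)$. Its cell $\xi(y)$ is a compact subset of $\Sigma(y)$. So the $\xi$-measurable event $\{\xi(y)\subset\zeta^{-k}(y)\}$ has probability tending to one as $k\to\infty$. We have just shown that on this event $\om_1(-1)$ is uniform given $\xi\vee\eta^{-k}$. It is therefore uniform given $\xi$, and $\mu$ has uniform horizontal past. \qed

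\section{Concluding remarks and some open problems}

\subsection{Regularity}
Smoothness is used for the normal forms, where the number of derivatives needed depends on the exponents of the measure. It is used again for the finite rank approximation in Proposition \ref{gap}. The question in \cite{GC1} is posed for $C^1$ actions, and our proof does not reach that class.

\begin{problem}
Does every $C^2$ action of an expanding lattice on a closed manifold preserve a continuous Riemannian metric?
\end{problem}

\subsection{Lattices without expansion}
Condition (E2) is used only through Lemma \ref{mix}, once in each half of the proof. Corollary \ref{simple} is obtained from an arithmetic subgroup. We do not claim that the simple group itself is expanding, and we do not treat all the groups of \cite{BM}.

\begin{problem}
Can a simple cocompact lattice in a product of two trees act nontrivially by $C^\infty$ diffeomorphisms on a closed manifold?
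\end{problem}

\end{document}
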